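\documentclass[a4paper,11pt]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[titletoc]{appendix}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathcal E}
\newcommand{\I}{\mathcal I}
\newcommand{\W}{\mathcal W}
\newcommand{\Ex}{\mathbb E}
\newcommand{\tl}{{\vartheta,L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\eJ}{e_{\mathrm{Jel}}}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Var}{Var}
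\DeclareMathOperator{\spt}{spt}

\title{Three-Term Asymptotics and the Shape of Nuclei in the Dilute Liquid Drop Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the liquid drop model for nuclear matter in a uniform background of small relative density $\vartheta$. We determine the ground state energy per nucleon up to $o(\vartheta^{2/3})$, one order beyond the two known terms, with explicit control of the dependence on the size of the container. We also show that every minimizer consists entirely of well separated, nearly spherical nuclei of nearly equal volume.
\end{abstract}

\section{Introduction and Main Theorem}

In the liquid drop model, which goes back to Gamow \cite{Ga}, a nucleus is a measurable set $A\subset\R^3$ whose volume counts its nucleons. Its energy is
\[
\E[A]:=\Per(A)+D(1_A),\qquad D(g,g'):=\frac12\iint\frac{g(x)g'(y)}{|x-y|}\,dx\,dy,\qquad D(g):=D(g,g).
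\]
The isolated nucleus is understood thanks to a recent preprint of Chodosh and Gianocca \cite[Theorem 1.1, Corollary 1.2]{ChGi}, whose result we use. For $m\le V_*:=5(2-2^{2/3})/(2^{2/3}-1)\approx3.51$, the minimizers of $\E$ at volume $m$ are exactly the balls, and for $m>V_*$ there is no minimizer. Consequently,
\[
\mu_*:=\inf_{0<|A|<\infty}\frac{\E[A]}{|A|}=9\Big(\frac{\pi}{15}\Big)^{1/3}
\]
is attained precisely by the balls of volume $m_*:=5/2$.

The crust of a neutron star is modelled by many nuclei immersed in a uniform electron gas of relative density $\vartheta\in(0,1]$. With $Q_L:=(-L/2,L/2)^3$, one sets
\[
\E_\tl[\Omega]:=\Per(\Omega)+D(1_\Omega-\vartheta1_{Q_L}),\qquad
E_\tl:=\min\big\{\E_\tl[\Omega]:\ \Omega\subset Q_L,\ |\Omega|=\vartheta L^3\big\}.
\]
Emmert, Frank and K\"onig \cite{EFK} proved that
\begin{equation}\label{efk}
-C\vartheta^{1/5}\le\frac{E_\tl}{\vartheta L^3}-\mu_*\le C\vartheta^{1/3}+\frac{C}{\vartheta^{1/3}L},
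\end{equation}
where the upper bound requires $\vartheta\le\frac12$ and $\vartheta^{1/3}L\ge C$. For the thermodynamic limit $e(\vartheta):=\lim_{L\to\infty}L^{-3}E_\tl$, Frank, Lewin and Seiringer \cite{FLS} found the next term,
\begin{equation}\label{fls}
e(\vartheta)=\mu_*\vartheta+m_*^{2/3}\eJ\,\vartheta^{4/3}+o(\vartheta^{4/3}).
\end{equation}
They posed the derivation of an explicit error in the lower bound as an open problem.

The constant $\eJ$ is the jellium energy. For charges $q_x$ at the points of a finite set $X\subset\overline{Q_R}$, let
\[
J_R(X,q):=\frac12\sum_{x\ne y}\frac{q_xq_y}{|x-y|}-\sum_xq_x\int_{Q_R}\frac{dy}{|x-y|}+D(1_{Q_R}).
\]
Then $\eJ$ is the limit of $R^{-3}\min\{J_R(X,1):\#X=R^3\}$ as $R^3\to\infty$ in $\N$. This limit exists and satisfies $-1.4508\le\eJ\le-1.4442$, see \cite{LiNa,Le}.

The third term of the expansion involves one further jellium quantity.

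\begin{definition}\label{def}
A \emph{stationary state} is a random function $U$ on $\R^3$ whose law is invariant and ergodic under translations, and such that almost surely
\[
-\Delta U=4\pi\Big(\sum_{x\in X}\delta_x-1\Big),\qquad \inf_{x\neq y\in X}|x-y|\ge K^{-1},\qquad \big|U-\dist(\cdot,X)^{-1}\big|\le K,
\]
with a random set $X$ and some constant $K$. Its \emph{site potentials} are $\phi_x:=\lim_{y\to x}(U(y)-|y-x|^{-1})$ for $x\in X$. Writing $\langle g\rangle:=\Ex\sum_{x\in X\cap Q_1}g_x$, we define its energy and variance by
\[
W(U):=\frac12\Big(\langle\phi\rangle-\Ex\int_{Q_1}U\Big),\qquad \Var(U):=\langle\phi^2\rangle-\langle\phi\rangle^2 .
\]
We call $U$ a \emph{ground state} if $W(U)=\eJ$, and we set $\sigma^2:=\sup\{\Var(U):U\text{ is a ground state}\}$.
\end{definition}

For a randomly translated lattice, $W$ is the Madelung energy and $\Var=0$. We shall see that $W\ge\eJ$, that ground states exist, and that $\sigma<\frac23|\eJ|$. Hence
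\[
c_*:=\frac{m_*^{4/3}}{\mu_*}\Big(\eJ^2+\frac94\sigma^2\Big)
\]
is finite and positive. In fact, the proof gives $1.32<c_*<2.66$.

\begin{theorem}[Three-Term Asymptotics]\label{main}
There are a constant $C$ and a bounded function $\eta\ge0$ with $\eta(\vartheta)\to0$ as $\vartheta\to0$ for which the following is true.
\begin{enumerate}
\item[(i)] If $\vartheta\le\frac12$ and $\vartheta^{1/3}L\ge C$, then
\[
\frac{E_\tl}{\vartheta L^3}\le\mu_*+m_*^{2/3}\eJ\,\vartheta^{1/3}-\big(c_*-\eta(\vartheta)\big)\vartheta^{2/3}+\frac CL+\frac{C}{(\vartheta L^3)^2}.
\]
\item[(ii)] If $\vartheta\le1$ and $L>0$, then
\[
\frac{E_\tl}{\vartheta L^3}\ge\mu_*+m_*^{2/3}\eJ\,\vartheta^{1/3}-\big(c_*+\eta(\vartheta)\big)\vartheta^{2/3}-\frac CL .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Letting $L\to\infty$, we obtain
\[
e(\vartheta)=\mu_*\vartheta+m_*^{2/3}\eJ\,\vartheta^{4/3}-c_*\vartheta^{5/3}+o(\vartheta^{5/3}).
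\]
Thus the remainder in \eqref{fls} is of exact order $\vartheta^{5/3}$, which solves the problem from \cite{FLS}. The new term arises because each nucleus adapts its volume to the potential at its site. With $\sigma=0$, it agrees with the Wigner--Seitz approximation used in astrophysics, see for instance \cite{RPW}.
\end{remark}

\begin{remark}
At fixed $\vartheta$, the rate $L^{-1}$ goes back to Alberti, Choksi and Otto \cite{ACO}. Here the constant in front of it does not depend on $\vartheta$, in contrast to \eqref{efk}. The last term in (i) accounts for the fact that $\vartheta L^3/m_*$ need not be an integer.
\end{remark}

The proof rests on the following description of minimizers.

\begin{theorem}[Structure of Minimizers]\label{structure}
There are $c,C>0$ such that for $\vartheta\le c$ and $\vartheta^{1/3}L\ge C$, every minimizer for $E_\tl$ is, up to a null set, a disjoint union of sets $\Omega_1,\dots,\Omega_n$ with barycenters $x_1,\dots,x_n$ and the following properties.
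\begin{enumerate}
\item[(i)] The $x_j$ are at distance at least $c\vartheta^{-1/3}$ from each other and from $\partial Q_L$. Every point of $Q_L$ is within distance $C\vartheta^{-1/3}$ of some $x_j$.
\item[(ii)] $\big||\Omega_j|-m_*\big|\le C\big(\vartheta^{1/3}+(\vartheta L^3)^{-1}\big)$ for all $j$.
\item[(iii)] With $\frac{4\pi}3r_j^3=|\Omega_j|$, we have $\partial\Omega_j=\{x_j+r_j(1+\psi_j(\xi))\xi:\xi\in\mathbb S^2\}$ and $\|\psi_j\|_{C^2}\le C\vartheta$. In particular, $\Omega_j$ is strictly convex. However, no $\Omega_j$ is exactly a ball.
\end{enumerate}
\end{theorem}

The exponent $1/3$ in (ii) is optimal, see Corollary \ref{cor}. Earlier results on the components of minimizers concern coupled limits. The regime $\vartheta\sim L^{-3}$ was studied by Choksi and Peletier \cite{ChPe} and by Cicalese and Spadaro \cite{CiSp}, and the regime $\vartheta\sim L^{-2}$ by Kn\"upfer, Muratov and Novaga \cite{KMN}. For the planar problem, see \cite{GMS}. Theorem \ref{structure} applies to every single nucleus, and $L$ may be arbitrarily large at fixed $\vartheta$.

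Minimizers are expected to be periodic arrays of almost round nuclei when $\vartheta$ is small \cite{EFK}. Theorem \ref{structure} proves the part of this conjecture which concerns the shape. We do not prove periodicity. We show in Corollary \ref{cor} that the arrangement converges locally to jellium ground states. According to Wigner's conjecture, these are body-centered cubic lattices, which would give $\sigma=0$. That conjecture is open, although Muratov and Novaga \cite{MuNo} have settled the comparison among lattices. We can neither show $\sigma=0$ unconditionally nor give a rate for $\eta$.

Several of our tools have a history. Penalizing a volume constraint is a standard device, see \cite{AFM}. The separation of the charges adapts an unpublished argument of Lieb, see \cite[Lemma 25]{Le}. Smearing, screening and averaging over translations follow the approach of Sandier, Rougerie and Serfaty \cite{SaSe,RoSe}. Our screening construction is different, and it ends with a rounding argument as in \cite{Li,AgSv}. The proof of \eqref{fls} in \cite{FLS} is independent of \cite{ChGi}, whereas ours is not.

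Section \ref{sec2} analyzes minimizers, and Section \ref{sec3} reduces the problem to point charges of variable size. The upper and lower bounds are proved in Sections \ref{sec4} and \ref{sec5}. The appendix contains the proof of Theorem \ref{structure} (iii).

\paragraph{Notation.} Throughout, $\eps:=\vartheta^{1/3}$ and $M:=\vartheta L^3$. The letters $c,C$ denote positive constants, which are universal unless stated otherwise. We write $v_A:=1_A*|\cdot|^{-1}$ and $\I[A]:=\E[A]-\mu_*|A|\ge0$. The value of $\I$ on a ball of volume $m=m_*q$ is
\begin{equation}\label{f}
f(m):=\mu_*m_*\big(\tfrac23q^{2/3}+\tfrac13q^{5/3}-q\big)=\tfrac19\mu_*m_*(q-1)^2+O(|q-1|^3),
\end{equation}
and $f''>0$ on $[2,3]$. A set is \emph{$d$-separated} if its points have mutual distances at least $d$.

\section{Structure of Minimizers}\label{sec2}

The aim of this section is the following statement.

\begin{proposition}[Decomposition into Nuclei]\label{prop2}
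Let $\eps+M^{-1}$ be sufficiently small, let $\Omega$ be a minimizer for $E_\tl$, and let $v:=v_\Omega-\vartheta v_{Q_L}$. Then $\Omega$ is a disjoint union of sets $\Omega_j$ of diameter at most $C$ which satisfy (i) and (ii) of Theorem \ref{structure}, and
\begin{equation}\label{vbound}
|v(x)|\le C\eps+C\big(1+\min\nolimits_j|x-x_j|\big)^{-1}.
\end{equation}
If $\Omega_j^\circ$ is the ball with the same volume and barycenter as $\Omega_j$, then
\begin{equation}\label{balls}
|\Omega_j\triangle\Omega_j^\circ|\le C\vartheta,\qquad \E_\tl\big[\textstyle\bigcup_j\Omega_j^\circ\big]\le E_\tl+C\vartheta^2M .
\end{equation}
Moreover, for every $A\subset Q_L$,
\begin{equation}\label{pen}
E_\tl-\mu_*M\le\E_\tl[A]-\mu_*|A|+C(\eps+M^{-1})\big||A|-M\big|.
\end{equation}
\end{proposition}

We need two lemmas. The first one is also contained in \cite[Section 2]{GaZh}.

\begin{lemma}\label{stab}
Let $|A|=m\in[2,3]$ and let $B$ be a ball of volume $m$. Then
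\[
\I[A]-f(m)\ge c\big(\Per(A)-\Per(B)\big)\ge c'\min_x|A\triangle(B+x)|^2 .
\]
\end{lemma}

\begin{proof}
Applying \cite{ChGi} to the dilate of $A$ with volume $V_*$ gives
\[
D(1_A)-D(1_B)\ge-\frac m{V_*}\big(\Per(A)-\Per(B)\big).
\]
This is the first inequality. The second one is the quantitative isoperimetric inequality \cite{FMP}.
\end{proof}

\begin{lemma}\label{mv}
Let $A\subset Q_L$ and $w=v_A-\vartheta v_{Q_L}$. For all $y\in\R^3$ and $r>0$,
\begin{equation}\label{mean}
w(y)\ge\fint_{\partial B_r(y)}w+\int_A\Big(\frac1{|y-z|}-\frac1r\Big)_+dz-\frac{2\pi}3\vartheta r^2 .
\end{equation}
If $\inf w<0$, then there is $y\in\overline{Q_L}$ such that for all $r>0$
\begin{equation}\label{hole}
\int_{B_r(y)}(w-\inf w)+|A\cap B_r(y)|\le C_r\vartheta .
\end{equation}
\end{lemma}

\begin{proof}
Inequality \eqref{mean} follows from Newton's theorem. Since $w$ is harmonic outside $\overline{Q_L}$ and vanishes at infinity, a negative infimum is attained at some $y\in\overline{Q_L}$. Using \eqref{mean} at this point with all radii up to $2r$, we obtain \eqref{hole}.
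\end{proof}

\begin{proof}[Proof of Proposition \ref{prop2}]
Let $\delta:=K(\eps+M^{-1})$, with $K\ge1$ to be chosen in Step 4. We assume that $\delta$ is smaller than a universal constant. No constant in Steps 1--4 depends on $K$. The functional
\[
\mathcal P[A]:=\E_\tl[A]-\mu_*|A|+\delta\big||A|-M\big|,\qquad A\subset Q_L,
\]
has a minimizer by compactness in $BV$. Until the end of Step 4, $\Omega$ denotes any such minimizer and $v$ its potential. We take $\Omega$ to be contained in the support $\spt\Omega$ of the measure $1_\Omega\,dx$.

\medskip
\textit{Step 1: Insertion of a Ball.} We claim that
\begin{equation}\label{step1}
v\ge-2\delta\qquad\text{and}\qquad|\Omega|>M-m_* .
\end{equation}
Suppose that $\inf v<0$, and take $y$ as in \eqref{hole}. Choose a ball $B\subset Q_L\cap B_4(y)$ of volume $m_*$ and let $A=B\setminus\Omega$. Then $|A|=m_*+O(\vartheta)$ and
\[
0\le\mathcal P[\Omega\cup B]-\mathcal P[\Omega]\le\E[B]-\mu_*|A|+\int_Av+\delta|A|\le(\inf v+\delta)|A|+C\vartheta .
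\]
This gives the first claim. If $|\Omega|\le M-m_*$, then $v<0$ near infinity, and the same inequality holds with $-\delta$ in place of $\delta$. This is impossible since $\delta\ge\eps\gg\vartheta$.

\medskip
\textit{Step 2: Decomposition into Clusters.} Let $k(z):=(|z|^{-1}-\eps)_+$. By \eqref{step1} and \eqref{mean} with $r=1/\eps$, we have $v\ge1_\Omega*k-C\delta$.

Fix $x\in\spt\Omega$, and let $A_r=\Omega\cap B_r(x)$ and $V(r)=|A_r|$. For almost every $r$,
\[
\E_\tl[\Omega]-\E_\tl[\Omega\setminus A_r]=\Per(A_r)-2V'+\int_{A_r}v-D(1_{A_r}).
\]
Since $\int_{A_r}1_{A_r}*k\ge2D(1_{A_r})-\eps V^2$, minimality implies
\begin{equation}\label{cut}
\I[A_r]+\int_{A_r}1_{\Omega\setminus A_r}*k\le2V'+C\delta V+\eps V^2 .
\end{equation}
As long as $V$ is small, \eqref{cut} and the isoperimetric inequality give $V^{2/3}\le V'$. Therefore
\begin{equation}\label{density}
|\Omega\cap B_1(x)|\ge c\qquad\text{for all }x\in\spt\Omega .
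\end{equation}
Next, we use \eqref{cut} at a radius $r\in(1,2)$ with $V'(r)\le|B_2|$ and find
\[
\int_{\Omega\setminus B_2(x)}\big((|z-x|+2)^{-1}-\eps\big)_+dz\le C .
\]
If $\spt\Omega$ meets each of the shells $\{||z-x|-4i|<1\}$, $1\le i\le i_0$, then by \eqref{density} the left side is at least $c\sum_{i\le i_0}((4i+4)^{-1}-\eps)$. For a large universal $i_0$ and small $\eps$ this is a contradiction.

Hence one of these shells is empty. For $r$ in its range we have $V'=0$, so the right side of \eqref{cut} is at most $C\delta$. It follows that $\I[A_r]\le C\delta$ and, by \eqref{density}, that $A_r$ has distance at least $c/\delta$ from $\Omega\setminus A_r$.

Two clusters obtained in this way are equal or disjoint. Thus $\Omega$ is the union of finitely many sets $\Omega_1,\dots,\Omega_n$ with
\[
\operatorname{diam}\Omega_j\le C,\qquad m_j:=|\Omega_j|\ge c,\qquad\I[\Omega_j]\le C\delta,\qquad\dist(\Omega_i,\Omega_j)\ge c/\delta\quad(i\ne j).
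\]
As $\delta\to0$, such sets subconverge after translation to a nontrivial zero of $\I$, that is, to a ball of volume $m_*$. So we may assume that $m_j\in[2,3]$. Then $n\ge cM$ by \eqref{step1}.

\medskip
\textit{Step 3: Potential Bounds.} Let $x_j$ be the barycenter of $\Omega_j$, and set
\[
\varphi_j:=v-v_{\Omega_j},\qquad\beta_j:=\fint_{\Omega_j}\varphi_j,\qquad\beta:=\max_j\beta_j .
\]
We have $\inf\varphi_j<0$. Indeed, if $|\Omega|-m_j<M$, then $\varphi_j<0$ near infinity. Otherwise, removing $\Omega_j$ shows that $\I[\Omega_j]+m_j\beta_j+\delta m_j\le0$.

Apply \eqref{hole} to $A=\Omega\setminus\Omega_j$ with a large universal $r$. By \eqref{density}, $B_{r-1}(y)$ does not meet $A$. Moving $\Omega_j$ into $Q_L\cap B_{r-2}(y)$ cannot decrease the energy, and therefore
\begin{equation}\label{move}
\beta_j\le\inf\varphi_j+C\vartheta\le C\vartheta .
\end{equation}
Since $v\ge\varphi_j$ for every $j$, we get $v\ge\beta-C\vartheta$. Now \eqref{mean} with $r=1/\eps$ gives
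\[
\varphi_j\ge\beta-C\eps+1_{\Omega\setminus\Omega_j}*k\qquad\text{on }\Omega_j .
\]
We average this over $\Omega_j$ and use $\beta_j\le\beta$. This yields $\beta_j\ge\beta-C\eps$, and also $|x_i-x_j|\ge4\rho$ for $i\ne j$, where $\rho=c_1/\eps$ with a universal $c_1>0$.

In $B_{3\rho}(x_j)$ we have $|\Delta\varphi_j|\le4\pi\vartheta$. Harnack's inequality for $\varphi_j-\inf\varphi_j$, together with \eqref{move} and the interior gradient estimate, shows that
\begin{equation}\label{harnack}
|\varphi_j-\beta|\le C\eps,\qquad|\nabla\varphi_j|\le C\eps^2\qquad\text{in }B_\rho(x_j).
\end{equation}
In particular, $v\le\beta+C\eps$ on the spheres $\partial B_\rho(x_j)$. Outside these spheres $v$ is subharmonic, so $v\le(\beta+C\eps)_+$ there.

If $\beta+C\eps<0$, the strong maximum principle gives $v<0$ in this exterior region. The mean of $v$ over a large sphere $\partial B_r$ equals $(|\Omega|-M)/r$. We conclude that
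\begin{equation}\label{beta}
\beta\ge-C\eps\qquad\text{if }|\Omega|\ge M .
\end{equation}

\medskip
\textit{Step 4: The Volumes and the Constraint.} Replace each $\Omega_j$ by a set $\Omega_j'\subset Q_L\cap B_C(x_j)$, and let $g_j=1_{\Omega_j'}-1_{\Omega_j}$. Then $\E_\tl-\mu_*|\cdot|$ changes by
\begin{equation}\label{change}
\sum_j\Big(\I[\Omega_j']-\I[\Omega_j]+\int g_j\varphi_j\Big)+\sum_{i\ne j}D(g_i,g_j),
\end{equation}
where $|D(g_i,g_j)|\le C\eps\|g_i\|_1\|g_j\|_1$. If we only replace one $\Omega_j$ by a ball of the same volume, \eqref{harnack} gives $\I[\Omega_j]-f(m_j)\le C\eps^2$. By Lemma \ref{stab}, both $\Per(\Omega_j)$ and $D(1_{\Omega_j})$ are then within $C\eps^2$ of their values for that ball.

For small $|t|$, let $\Omega_j^t$ be a dilate of $\Omega_j$ with volume $m_j+t$. We choose the center of the dilation within bounded distance of $x_j$ and on all faces of $Q_L$ that are close to $\Omega_j$. Then $\Omega_j^t\subset Q_L$. For $\Omega_j'=\Omega_j^t$ we have $\|g_j\|_1\le C|t|\Per(\Omega_j)\le C|t|$. By scaling and \eqref{harnack}, the $j$-th term of the first sum in \eqref{change} is
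\begin{equation}\label{dil}
t\big(f'(m_j)+\beta\big)+O(\eps|t|+t^2).
\end{equation}
We now make three comparisons which preserve the total volume.
\begin{itemize}
\item Change $m_i$ by $t$ and $m_j$ by $-t$, and let $t\to0$ from either side. This gives $|f'(m_i)-f'(m_j)|\le C\eps$.
\item Remove $\Omega_1$ and enlarge all other clusters by $t=m_1/(n-1)$. Since $\I[\Omega_1]\ge0$, this gives $f'(m_1)\ge-C(\eps+n^{-1})$.
\item Insert a ball of volume $m_*$ in $Q_L$ at distance $\rho/2$ from $x_1$, and shrink all clusters by $m_*/n$. On the new ball $v\le\beta+C\eps$, so it contributes at most $m_*\beta+C\eps$. This gives $f'(m_1)\le C(\eps+n^{-1})$.
\end{itemize}
Thus $|f'(m_j)|\le C(\eps+M^{-1})$ for all $j$. This implies (ii) of Theorem \ref{structure}.

Suppose that $|\Omega|\ne M$. Dilating $\Omega_1$ alone, we obtain from \eqref{dil} that $|f'(m_1)+\beta\pm\delta|\le C\eps$, where $\pm$ is the sign of $|\Omega|-M$. For the upper sign we use \eqref{beta}, and for the lower sign \eqref{move}. In both cases $\delta\le C(\eps+M^{-1})$, which is false once $K>C$.

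We fix such a $K$. Then $|\Omega|=M$, so $\min\mathcal P=E_\tl-\mu_*M$, and $\mathcal P$ has the same minimizers as the constrained problem. This proves \eqref{pen}. Moreover, $|\beta|\le C\eps$, and \eqref{vbound} follows from Step 3.

\medskip
\textit{Step 5: Distance to the Boundary.} Suppose that $\eps\dist(x_j,\partial Q_L)\to0$ along a sequence with $\eps+M^{-1}\to0$. By \eqref{vbound}, \eqref{move} and \eqref{harnack}, the functions $\eps^{-1}(\varphi_j-\inf\varphi_j)(x_j+\cdot/\eps)$ subconverge to a function $w$ with
\[
-\Delta w=4\pi\Big(m_*\sum_{y\in Y}\delta_y-1_\Lambda\Big),\qquad w(0)=0,\qquad0\le w\le C+\frac C{\dist(\cdot,Y)}.
\]
Here $\Lambda$ is a product of open lines and half-lines with $0\in\partial\Lambda$, and $Y\subset\overline\Lambda\setminus B_{4c_1}$ is $4c_1$-separated.

Near the origin $w$ is $C^1$, so $\nabla w(0)=0$. In the connected set $\R^3\setminus\overline\Lambda$, the function $w$ is harmonic, and Hopf's lemma forces $w=0$ there. Let $d$ be the affine function which measures the distance to one face of $\Lambda$. Near a generic point of that face, $w-2\pi d_+^2$ is harmonic and vanishes on one side. By analyticity, $w=2\pi d^2$ in $\Lambda\setminus Y$. This contradicts the upper bound on $w$. Hence $\dist(x_j,\partial Q_L)\ge c/\eps$.

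To complete (i), let $y\in Q_L$ and $1/\eps\le r\le L$, and suppose that $B_{2r}(y)$ contains no $x_j$. Newton's theorem gives $\fint_{\partial B_r(y)}v-v(y)\ge c\vartheta r^2$, while the left side is at most $C\eps$ by \eqref{vbound}. Thus $r\le C/\eps$.

\medskip
\textit{Step 6: Comparison with Balls.} By Step 5, $\Delta\varphi_j=4\pi\vartheta$ in $B_{c/\eps}(x_j)$. So \eqref{harnack} implies
\begin{equation}\label{hess}
|\nabla^2\varphi_j|\le C\vartheta\qquad\text{in }B_{c/(2\eps)}(x_j).
\end{equation}
The function $g_j=1_{\Omega_j^\circ}-1_{\Omega_j}$ has vanishing charge and dipole moment, so $|\int g_j\varphi_j|\le C\vartheta\|g_j\|_1$.

If a translate $\Omega_j^\circ+x$ meets $\Omega_j$, then comparing barycenters gives $|x|\le C|\Omega_j\triangle(\Omega_j^\circ+x)|$. Consequently, $\|g_j\|_1\le C\min_x|\Omega_j\triangle(\Omega_j^\circ+x)|$. Lemma \ref{stab} and \eqref{change} now yield
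\[
c\|g_j\|_1^2\le\I[\Omega_j]-f(m_j)\le C\vartheta\|g_j\|_1 ,
\]
which is the first bound in \eqref{balls}. Finally, we replace all clusters by balls at once. Each term in the first sum of \eqref{change} is at most $C\vartheta^2$, and $|D(g_i,g_j)|\le C\vartheta^2|x_i-x_j|^{-5}$ by Taylor expansion. Summing gives the second bound.
\end{proof}

\section{Reduction to Point Charges}\label{sec3}

A \emph{configuration} is a discrete set $X$ together with charges $q_x\in[\frac12,2]$. For $s>0$ we consider
\[
H_{s,R}(X,q):=J_R(X,q)+\frac1{2s}\sum_{x\in X}(q_x-1)^2,\qquad h_R(s):=\min H_{s,R}.
\]
The minimum is taken over all finite configurations in $\overline{Q_R}$, with no constraint on the number of points or on the total charge. It is attained because $J_R\to\infty$ as $\#X\to\infty$ or as two points collide. We write
\[
U:=\sum_{x\in X}\frac{q_x}{|\cdot-x|}-v_{Q_R},\qquad U_x:=U-\frac{q_x}{|\cdot-x|},\qquad\phi_x:=U_x(x).
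\]
From now on, $s$ is small and $R\ge4$.

Let $\omega$ be a smooth radial probability density supported in $B_a$, where $a\le\frac1{16}$. We set
\[
\omega_x:=\omega(\cdot-x),\qquad\gamma:=\frac{2\pi}3\int|y|^2\omega(y)\,dy,\qquad u:=\Big(\sum_xq_x\omega_x-1_{Q_R}\Big)*|\cdot|^{-1}.
\]
If $X$ is $2a$-separated, Newton's theorem gives, for arbitrary nonnegative charges,
\begin{equation}\label{smear}
J_R(X,q)\ge D\Big(\sum_xq_x\omega_x-1_{Q_R}\Big)-\sum_x\big(q_x^2D(\omega)+\gamma q_x\big),
\end{equation}
with equality if all balls $B_a(x)$ lie in $Q_R$. Likewise, whenever $B_a(x)\subset Q_R$,
\begin{equation}\label{site}
\phi_x=\int u\,\omega_x-2q_xD(\omega)-\gamma .
\end{equation}

\begin{lemma}[A priori bounds]\label{apriori}
There is a universal choice of $a\le\frac1{32}$ and $\omega$ such that every minimizer of $H_{s,R}$ is $8a$-separated and satisfies
\[
-C\le\phi_x\le0,\qquad q_x=1-s\phi_x,\qquad\|u\|_{C^{1,1/2}(\R^3)}\le C .
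\]
If $\dist(x,\partial Q_R)\ge1$, then also $\nabla U_x(x)=0$ and $(2-q_x)\phi_x\ge-1.92$.
\end{lemma}

\begin{proof}
Inserting a unit charge at $y$ changes the energy by $U(y)$. So $U\ge0$ in $\overline{Q_R}$, and then everywhere by the maximum principle. Removing $x$ shows that $(q_x-1)^2/(2s)+q_x\phi_x\le0$. Hence, by the mean value inequality as in \eqref{mean},
\[
0\ge\phi_x\ge-2-\frac{2\pi}3+\sum_{y\ne x}q_y\big(|x-y|^{-1}-1\big)_+ .
\]
This gives the separation, which fixes $a$, and the bound on $\phi_x$. It also gives $(q_x-1)^2\le Cs$. We may therefore differentiate in $q_x$ and obtain $q_x=1-s\phi_x$. For interior points we may differentiate in $x$ as well, which gives $\nabla U_x(x)=0$.

We have $U_x\ge-C$ on $\partial B_{4a}(x)$ and $|\Delta U_x|\le4\pi$ inside, so $U_x\ge-C$ in $B_{4a}(x)$. Since $U_x(x)\le0$, Harnack's inequality gives $|U_x|\le C$ in $B_{2a}(x)$. Outside these balls, $U$ is subharmonic and equal to $u$. Thus $u$ is bounded. Since $\Delta u$ is bounded too, the $C^{1,1/2}$ bound follows.

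Finally, replace $x$ by two unit charges at $x\pm r\xi$ and average over $\xi\in\mathbb S^2$. This gives $(2-q_x)\phi_x+\frac{4\pi}3r^2+\frac1{2r}\ge0$, and we take $r=0.39$.
\end{proof}

The next lemma converts any piece of a configuration with bounded electric field into a trial state, at a cost of surface order. Here $\omega$ is arbitrary.

\begin{lemma}[Screening]\label{screen}
Let $(X,q)$ be $4a$-separated, and let $F$ be a bounded vector field with $\Div F=4\pi(\sum_xq_x\omega_x-1)$ in $Q_R$. Set
\[
\W(Q_R):=\frac1{8\pi}\int_{Q_R}|F|^2+\sum_{x\in X\cap Q_R}\Big(\frac{(q_x-1)^2}{2s}-q_x^2D(\omega)-\gamma q_x\Big).
\]
Then for each $k\in\N$ there is a $2a$-separated configuration $(X',q')$ in $Q_{kR}$, at distance at least $2a$ from the boundary, such that
\[
H_{s,kR}(X',q')\le k^3\big(\W(Q_R)+CR^2\big),\qquad\Big|\sum q'_x-(kR)^3\Big|<2 .
\]
Each new charge equals $1$ or one of the old charges, and $C$ depends only on $\omega$ and $\|F\|_\infty$. If $q\equiv1$ and $(kR)^3\in\N$, then $\#X'=(kR)^3$.
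\end{lemma}

\begin{proof}
\textit{Step 1: Cutting Off the Field.} Let $K=\max\{1,\|F\|_\infty\}$, $d=\dist(\cdot,\R^3\setminus Q_R)$ and $\chi=1-e^{-(d-1)_+/K}$. Then, in all of $\R^3$,
\[
\frac1{4\pi}\Div(\chi F)=\sum_xq_x\chi\omega_x+b-1_{Q_R},\qquad b:=(1-\chi)1_{Q_R}+\frac{\nabla\chi\cdot F}{4\pi}.
\]
The exponential profile satisfies $|\nabla\chi|\le(1-\chi)/K$, so $0\le b\le2(1-\chi)$.

\medskip
\textit{Step 2: Fractional Occupation Numbers.} For $x\in X$ put $p_x=\int\chi\omega_x$. Divide $Q_R$ into equal cubes $P$ with side length in $[\frac12,\frac34]$. Since $X$ is $4a$-separated, each $P$ contains a point $y_P$ which is within $2a$ of its center and satisfies $\dist(y_P,X)\ge2a$. We give this point the charge $1$ and the weight $p_{y_P}=\int_Pb\in[0,1]$.

Let $Y$ consist of all these points, old and new, that have positive weight. This set is $2a$-separated and has distance at least $2a$ from $\partial Q_R$.

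The functions $q_x(p_x-\chi)\omega_x$ and $p_{y_P}\omega_{y_P}-b1_P$ have mean zero and are bounded by $Ce^{-d/K}$. By solving a Neumann problem in $B_a(x)$ or $P$, we write each of them as the divergence of a field supported there, with $L^2$ norm at most $Ce^{-d/K}$. Adding $4\pi$ times these fields to $\chi F$, we obtain a field $F'$ supported in $\overline{Q_R}$ with
\[
\Div F'=4\pi\Big(\sum_{y\in Y}p_yq_y\omega_y-1_{Q_R}\Big),\qquad\int|F'|^2\le\int_{Q_R}|F|^2+CR^2 .
\]
Here we used $\int_{Q_R}e^{-d/K}\le CR^2$. In the same way, $\sum_{x\in X\cap Q_R}(1-p_x)\le CR^2$.

Now tile $Q_{kR}$ with $k^3$ copies of $(Y,p,q,F')$, keeping the notation. Then $\sum p_yq_y=(kR)^3$. Recall that $D(g)\le\frac1{8\pi}\int|F'|^2$ whenever $\Div F'=4\pi g$. The equality case of \eqref{smear} therefore yields
\[
\Phi(p):=J_{kR}(Y,pq)+\sum_yp_y\frac{(q_y-1)^2}{2s}\le k^3\big(\W(Q_R)+CR^2\big).
\]

\medskip
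\textit{Step 3: Rounding.} Minimize $\Phi$ over all $p\in[0,1]^Y$ with $\sum p_yq_y=(kR)^3$. Along the variation $(p_y+t/q_y,\ p_{y'}-t/q_{y'})$, the second derivative of $\Phi$ is $-2/|y-y'|<0$. So a minimizer has at most one coordinate outside $\{0,1\}$, and it has none if $q\equiv1$ and $(kR)^3\in\N$. As $\Phi$ is affine in that coordinate, we can round it to $0$ or $1$ without increasing $\Phi$. We then take $X'=\{y:p_y=1\}$.
\end{proof}

\begin{lemma}[Finite size corrections]\label{thermo}
The limit $h(s):=\lim_{R\to\infty}R^{-3}h_R(s)$ exists, and
\[
|h_R(s)-h(s)R^3|\le CR^2 .
\]
Moreover, there is a $2a$-separated configuration in $Q_R$, at distance at least $2a$ from the boundary, with $|q_x-1|\le Cs$, $|\sum q_x-R^3|<2$ and $H_{s,R}\le h(s)R^3+CR^2$.
\end{lemma}

\begin{proof}
Define $h(s)$ as the lower limit. For a minimizer in $Q_R$ and $F=-\nabla u$, inequality \eqref{smear} and Lemma \ref{apriori} give
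\begin{equation}\label{Wh}
-CR^3\le\W(Q_R)\le h_R(s)+CR^2 .
\end{equation}
So $h(s)$ is finite. Lemma \ref{screen} with $k\to\infty$ shows that $h(s)R^3\le h_R(s)+CR^2$.

Conversely, take minimizers in $Q_{R'}$, with $R'\to\infty$ along a sequence realizing the lower limit. Pack $Q_{R'}$ with $\lfloor R'/R\rfloor^3$ cubes of side length $R$. The remaining region, including the faces of these cubes, contributes at least $-C(RR'^2+R'^3/R)$ to $\W(Q_{R'})$. For large $R'$, one of the cubes therefore has $\W\le h(s)R^3+CR^2$. We apply Lemma \ref{screen} to it with $k=1$.
\end{proof}

We can now return to the liquid drop model.

\begin{proposition}[Reduction]\label{reduction}
Let $\eps+M^{-1}$ be sufficiently small, and set $\ell:=(m_*/\vartheta)^{1/3}$ and $s:=9m_*/(2\mu_*\ell)$. Then
\begin{align}
E_\tl/M&\le\mu_*+m_*\ell^{-1}h(s)+C\big(\vartheta+L^{-1}+M^{-2}\big),\label{redup}\\
E_\tl/M&\ge\mu_*+m_*\ell^{-1}h(2s)-C\big(\vartheta+L^{-1}\big).\label{redlow}
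\end{align}
If $M\ge1/\eps$, then \eqref{redlow} holds with $h(s)$ in place of $h(2s)$.
\end{proposition}

\begin{proof}
Let $R=L/\ell$, so that $M=m_*R^3$. Let $A\subset Q_L$ be a disjoint union of balls with centers $\ell x$, $x\in X$, volumes $m_*q_x$ and radii $r_x$. By Newton's theorem and \eqref{f},
\begin{align}
\E_\tl[A]-\mu_*|A|&=\sum_xf(m_*q_x)+\frac{m_*^2}\ell J_R(X,q)+\frac{2\pi}5\vartheta\sum_xm_*q_xr_x^2\label{exact}\\
&=\frac{m_*^2}\ell H_{s,R}(X,q)+O\Big(\sum_x\big(\vartheta+|q_x-1|^3\big)\Big).\label{approx}
\end{align}
For the upper bound, we insert the configuration from Lemma \ref{thermo} into \eqref{approx} and use \eqref{pen}. Since $R^2/(\ell M)\le C/L$ and $\eps/M\le C/L$, we obtain \eqref{redup}.

For the lower bound, we take the balls $\Omega_j^\circ$ and use \eqref{balls}. If $M\ge1/\eps$, then $|q_x-1|^3\le C\vartheta$ by Theorem \ref{structure} (ii), and we conclude by \eqref{approx} and Lemma \ref{thermo}. In general, we use \eqref{exact} together with $f(m_*q_x)\ge\frac1{18}\mu_*m_*(q_x-1)^2$.
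\end{proof}

\section{Upper Bound of the Ground State Energy}\label{sec4}

By Proposition \ref{reduction}, it remains to expand $h(s)$ at $s=0$. In this section we prove the following bound.

\begin{proposition}[Upper Bound]\label{upper}
For every ground state $U$,
\[
\limsup_{s\to0}\frac{h(s)-\eJ}s\le-\frac12\Big(\frac49\eJ^2+\Var(U)\Big).
\]
\end{proposition}

We first record what screening gives for random configurations.

\begin{lemma}\label{random}
Let $(X,q,F)$ be random with translation invariant law. Suppose that $X$ is $4a$-separated with $a\le\frac1{32}$, that $|F|$ is bounded by a constant, and that $\Div F=4\pi(\sum q_x\omega_x-1)$. Let
\[
w:=\frac1{8\pi}\Ex\int_{Q_1}|F|^2-\big\langle q^2D(\omega)+\gamma q\big\rangle .
\]
If $q\equiv1$, then $w\ge\eJ$. In general, if $0<\lambda\le2$ and $\lambda^3q$ takes values in $[\frac12,2]$, then
\begin{equation}\label{trial}
h(s)\le\lambda^2w+\frac{\langle(\lambda^3q-1)^2\rangle}{2s\lambda^3}.
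\end{equation}
\end{lemma}

\begin{proof}
For the first claim and for $\lambda=1$, apply Lemma \ref{screen} with $k=1$, take expectations and let $R^3\to\infty$ in $\N$. For general $\lambda$, apply this to $(\lambda X,\lambda^3q,\lambda F(\cdot/\lambda))$ with the density $\lambda^{-3}\omega(\cdot/\lambda)$. This scaling multiplies $w$ by $\lambda^2$.
\end{proof}

Given a stationary state $U$, choose $a\le\frac1{32}$ such that $X$ is $8a$-separated, and let
\[
u:=U-\sum_{x\in X}(\delta_x-\omega_x)*|\cdot|^{-1}.
\]
Then $u$ and $\nabla u$ are bounded, $-\Delta u=4\pi(\sum\omega_x-1)$, and \eqref{site} holds with $q\equiv1$. The divergence of a bounded stationary field has expectation zero. This gives $\langle1\rangle=1$, and it justifies integration by parts under the expectation. Since $\Ex\int_{Q_1}U=\Ex u(0)+\gamma$, we find
\begin{equation}\label{W}
W(U)=\frac12\big(\langle\phi\rangle-\Ex u(0)-\gamma\big)=\frac1{8\pi}\Ex|\nabla u(0)|^2-D(\omega)-\gamma .
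\end{equation}
In particular, $W(U)\ge\eJ$ by Lemma \ref{random}.

\begin{proof}[Proof of Proposition \ref{upper}]
We would like to change the charge at $x$ in proportion to $\langle\phi\rangle-\phi_x$. To keep the electric field bounded, we use local averages instead. For fixed $r>0$, set
\[
t_x:=\frac1{|B_r|}\sum_{y\in X\cap B_r(x)}(\phi_y-\phi_x).
\]
Then
\[
\sum_xt_x\omega_x=\frac1{2|B_r|}\sum_{|x-y|<r}(\phi_y-\phi_x)(\omega_x-\omega_y),\qquad
\omega_x-\omega_y=\Div\Big((y-x)\int_0^1\omega_{y+\theta(x-y)}\,d\theta\Big).
\]
So $4\pi\sum t_x\omega_x=\Div G$ with a bounded stationary field $G$. In particular, $\langle t\rangle=0$.

We apply Lemma \ref{random} with $q=1+st$, $F=-\nabla u+sG$ and $\lambda^3=1+\tau s$. Integration by parts, \eqref{site} and \eqref{W} give $w=\eJ+s\langle t\phi\rangle+O(s^2)$, where the error depends on $U$ and $r$. Hence
\[
\limsup_{s\to0}\frac{h(s)-\eJ}s\le\frac23\tau\eJ+\frac{\tau^2}2+\langle t\phi\rangle+\frac12\langle t^2\rangle .
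\]
We choose $\tau=-\frac23\eJ$ and let $r\to\infty$. The $t_x$ stay bounded, and by the ergodic theorem they converge almost surely to $\langle\phi\rangle-\phi_x$. So the last two terms converge to $-\frac12\Var(U)$.
\end{proof}

\section{Lower Bound of the Ground State Energy}\label{sec5}

We now prove the matching bound, and then deduce Theorem \ref{main}.

\begin{proposition}[Lower Bound]\label{lower}
Ground states exist, $\sigma<\frac23|\eJ|$, and
\[
\liminf_{s\to0}\frac{h(s)-\eJ}s\ge-\frac12\Big(\frac49\eJ^2+\sigma^2\Big).
\]
\end{proposition}

The slope of $h$ is governed by the mean square of the site potentials. The main difficulty is to exclude a contribution from slow variations of the potential across the box, which no single ground state would detect. We do this with the help of the stress tensor
\[
S:=\frac1{4\pi}\Big(\nabla u\otimes\nabla u-\frac12|\nabla u|^2\,\mathrm{Id}\Big)-\sum_xq_x\omega_x\,\nabla u\otimes(\cdot-x).
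\]

\begin{lemma}[Ground states carry no shear stress]\label{stress}
Let $U$ be a ground state for which $X$ is $8a$-separated, $a\le\frac1{32}$. Then $\Ex S(0)=c_0\,\mathrm{Id}$, where $c_0$ depends only on $\omega$.
\end{lemma}

\begin{proof}
Let $T$ be a traceless matrix, $A=e^{\tau T}$ and $F=-\nabla u$. The field
\[
G_\tau(y):=4\pi\,Ty\int_0^\tau\omega(e^{-\theta T}y)\,d\theta
\]
satisfies $\Div G_\tau=4\pi(\omega-\omega\circ A^{-1})$. Consequently,
\[
F_\tau(y):=AF(A^{-1}y)+\sum_xG_\tau(y-Ax)
\]
is a bounded stationary field with divergence $4\pi(\sum\omega_{Ax}-1)$. By Lemma \ref{random} and \eqref{W}, the function $\tau\mapsto\Ex|F_\tau(0)|^2$ has a local minimum at $\tau=0$. Uniformly in $z$,
\[
F_\tau(Az)=F(z)+\tau\Big(TF(z)+4\pi\sum_x\omega_x(z)\,T(z-x)\Big)+O(\tau^2).
\]
The vanishing of the derivative at $\tau=0$ thus reads $\sum_{i,j}T_{ij}\,\Ex S_{ij}(0)=0$. So $\Ex S(0)$ is a multiple of the identity. Its trace is
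\[
-\frac1{8\pi}\Ex|\nabla u(0)|^2-\Big\langle\int\omega_x(z)\,\nabla u(z)\cdot(z-x)\,dz\Big\rangle .
\]
The first term is fixed by \eqref{W}. The second one is fixed by Gauss's theorem, applied to the spheres around $x$ of radius at most $a$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lower}]
Choose a minimizer of $H_{s,R}$ for each $s$ and $R$, and let
\[
\Theta(s):=\limsup_{R\to\infty}R^{-3}\sum_x\phi_x^2,\qquad\Theta_0:=\limsup_{s\to0}\Theta(s).
\]
Select $s_k\to0$ and $R_k\ge s_k^{-2}$ along which $R_k^{-3}\sum\phi_x^2\to\Theta_0$. We use $a$ and $\omega$ from Lemma \ref{apriori}.

\medskip
\textit{Step 1: A Stationary Limit.} Consider the triples $(X,q,u)$ with $X$ $8a$-separated, $q\in[\frac12,2]$ and $\|u\|_{C^{1,1/2}}\le C$. They form a compact metrizable space under vague convergence of $\sum q_x\delta_x$ and $C^1_{\rm loc}$ convergence of $u$. On this space we define $\phi_x$ by \eqref{site}.

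Translate the $k$-th minimizer by a uniformly distributed point of $Q_{R_k}$. Along a subsequence, the resulting laws converge to a translation invariant measure $\mathbb P$. Almost surely, $q\equiv1$ and $-\Delta u=4\pi(\sum\omega_x-1)$. Spatial averages of continuous local quantities converge to their expectations under $\mathbb P$. In particular, $\#X_k/R_k^3\to1$ and $\langle\phi^2\rangle_{\mathbb P}=\Theta_0$.

The ergodic components of $\mathbb P$ are stationary states, so each has energy at least $\eJ$. By \eqref{Wh}, \eqref{W} and Lemma \ref{thermo}, their average energy is at most $\liminf h(s_k)$. On the other hand, $h$ is nonincreasing and $h\le\eJ$ by definition. Hence $h(s)\to\eJ$ as $s\to0$, and almost every ergodic component is a ground state.

\medskip
\textit{Step 2: The Mean Site Potential.} We drop the index $k$, and we set $t_x=(q_x-1)/s=-\phi_x$ and $\lambda^3=1+\tau s$ with a fixed $\tau\in\R$. Since $J_{\lambda R}(\lambda X,\lambda^3q)=\lambda^5J_R(X,q)$,
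\[
H_{s,\lambda R}(\lambda X,\lambda^3q)-H_{s,R}(X,q)=s\sum_x\Big(\tau t_x+\frac{\tau^2}2\Big)+\frac53\tau s\,J_R(X,q)+O(s^2R^3).
\]
By Lemma \ref{thermo}, the left side is at least $\tau s\,h(s)R^3-o(sR^3)$. Also, $R^{-3}J_R(X,q)\to\eJ$. So every limit point $\bar t$ of $R^{-3}\sum t_x$ satisfies
\[
\tau\Big(\bar t+\frac23\eJ\Big)+\frac{\tau^2}2\ge0\qquad\text{for all }\tau\in\R .
\]
Therefore $\bar t=-\frac23\eJ$, that is, $\langle\phi\rangle_{\mathbb P}=\frac23\eJ$.

\medskip
\textit{Step 3: Absence of Slow Variations.} We claim that $\Ex u(0)$ has the same value in almost all ergodic components. Let $\rho_r=r^{-3}\rho_1(\cdot/r)$ be a smooth mollifier supported in $B_r$, with $r\ge1$. We work with the $k$-th minimizer in the cube $Q':=Q_{R_k-2r-4}$.

Put $g_x:=q_x\omega_x\nabla u$. In $Q_{R_k}$, with the divergence acting on the second index,
\[
\nabla u=\frac1{4\pi}\Div\Big(\nabla u\otimes\nabla u-\frac12|\nabla u|^2\,\mathrm{Id}\Big)+\sum_xg_x .
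\]
For the points $x$ within distance $r+a$ of $Q'$, the field $\nabla U_x$ is harmonic in $B_a(x)$. Thus $\int g_x=q_x\nabla U_x(x)=0$ by Lemma \ref{apriori}, and so
\[
\rho_r*g_x(y)=-\Div_y\int\!\!\int_0^1\rho_r\big(y-x-\theta(z-x)\big)\,g_x(z)\otimes(z-x)\,d\theta\,dz .
\]
Replacing the argument of $\rho_r$ by $y-z$ changes the integral by $O(r^{-4})$. For given $y$, this concerns $O(r^3)$ points $x$. Hence
\[
\nabla(\rho_r*u)=\Div N\quad\text{in }Q',\qquad N=\rho_r*S-c_0\,\mathrm{Id}+O(r^{-1}).
\]
We now use Ne\v cas' inequality: if $\nabla p=\Div N$ in a cube, then $\|p-\fint p\|_2\le C\|N\|_2$. It is the dual form of \cite[Theorem III.3.1]{Gal}, and by scaling its constant does not depend on the cube. Letting $k\to\infty$, we obtain
\[
\Ex_{\mathbb P}\big|\rho_r*u(0)-\Ex_{\mathbb P}u(0)\big|^2\le C\,\Ex_{\mathbb P}\big|\rho_r*S(0)-c_0\,\mathrm{Id}\big|^2+Cr^{-2}.
\]
Let $r\to\infty$ and apply the mean ergodic theorem. The right side tends to zero by Lemma \ref{stress}. The left side tends to the variance of $\Ex u(0)$ among the ergodic components. This proves the claim.

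By \eqref{W}, $\langle\phi\rangle=2\eJ+\Ex u(0)+\gamma$ is then also the same in almost all components. By Step 2, it equals $\frac23\eJ$. Consequently,
\begin{equation}\label{Theta}
\Theta_0=\langle\phi^2\rangle_{\mathbb P}\le\frac49\eJ^2+\sigma^2 .
\end{equation}

\medskip
\textit{Step 4: Conclusion.} Let $\kappa\in(0,1)$. We use the minimizer of $H_{s,R}$ as a trial state for $H_{\kappa s,R}$. Since $q_x-1=-s\phi_x$, this gives
\[
h(\kappa s)\le h(s)+\frac{(1-\kappa)s}{2\kappa}\,\Theta(s).
\]
Iterating this inequality and using $h(0+)=\eJ$, we get $\eJ\le h(s)+\frac s{2\kappa}\sup_{s'\le s}\Theta(s')$. We let $\kappa\to1$ and find
\[
\liminf_{s\to0}\frac{h(s)-\eJ}s\ge-\frac{\Theta_0}2 .
\]
Together with \eqref{Theta}, this is the asserted bound. Together with Proposition \ref{upper}, it shows that \eqref{Theta} is an equality.

By Lemma \ref{apriori}, $-1.92\le\phi_x\le0$ holds $\mathbb P$-almost surely. Hence
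\[
\frac49\eJ^2+\sigma^2=\langle\phi^2\rangle_{\mathbb P}\le1.92\,\langle-\phi\rangle_{\mathbb P}=1.28\,|\eJ|<\frac89\eJ^2 .
\]
This gives the bound on $\sigma$, and also the numerical bounds on $c_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Propositions \ref{upper} and \ref{lower} give $h(s)=\eJ-\frac s2(\frac49\eJ^2+\sigma^2)+o(s)$. With $\ell$ and $s$ as in Proposition \ref{reduction}, this means
\[
m_*\ell^{-1}h(s)=m_*^{2/3}\eJ\,\vartheta^{1/3}-c_*\vartheta^{2/3}+o(\vartheta^{2/3}).
\]
For small $\vartheta$, this proves (i), and it proves (ii) if $M\ge1/\eps$.

If $C\le M<1/\eps$, then $\vartheta^{2/3}\le1/L$, and (ii) follows from \eqref{redlow} because $h(2s)=\eJ+O(s)$. If $M\le C$, we use
\[
\E_\tl[\Omega]\ge\E[\Omega]-\vartheta\int_\Omega v_{Q_L}\ge M(\mu_*-C\vartheta L^2)
\]
together with $\vartheta L^2=M/L$. Finally, for $\vartheta$ bounded away from zero we may take $\eta$ large. Then (i) follows from \eqref{efk}, and (ii) from $E_\tl\ge0$.
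\end{proof}

The same arguments give further information on minimizers.

\begin{corollary}\label{cor}
Consider minimizers for $E_\tl$ with $\vartheta\to0$ and $\vartheta^{2/3}L\to\infty$.
\begin{enumerate}
\item[(a)] The mean volume of the nuclei is $m_*\big(1+3m_*^{2/3}\mu_*^{-1}|\eJ|\,\vartheta^{1/3}+o(\vartheta^{1/3})\big)$.
\item[(b)] Let $z$ be uniformly distributed in $Q_L$. The laws of $(\ell/m_*)\,v(z+\ell\,\cdot)$ on $L^1_{\rm loc}$ are precompact, and every limit is a mixture of ground states.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $R=L/\ell$, so that $sR\to\infty$. The points $x_j/\ell$ with charges $q_j=m_j/m_*$ satisfy $|q_j-1|\le Cs$ and $n/R^3\to1$. By \eqref{balls}, \eqref{approx} and \eqref{redup}, they also satisfy $H_{s,R}\le R^3(h(s)+o(s))$. The computation of $\bar t$ in Step 2 above uses nothing else, and it gives (a).

By \eqref{vbound} and \eqref{harnack}, the laws in (b) are precompact. Their limits are mixtures of stationary states, whose site potentials are the limits of the numbers $\ell\beta_j/m_*$. Moreover,
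\[
E_\tl-\mu_*M=\sum_j\I[\Omega_j]+\frac12\sum_jm_j\beta_j-\frac\vartheta2\int_{Q_L}v .
\]
We divide by $m_*^2R^3/\ell$ and use $\I\ge0$ and \eqref{redup}. It follows that the average of $W$ over the mixture is at most $\eJ$. Since $W\ge\eJ$, this proves (b).
\end{proof}

\begin{appendices}
\section{Appendix: The shape of the nuclei}

Parts (i) and (ii) of Theorem \ref{structure} are contained in Proposition \ref{prop2}. Here we prove part (iii). We fix $\alpha=\frac14$.

\medskip
\textit{Step 1: Regularity.} By \eqref{vbound} and \eqref{pen}, we have $\Per(\Omega_j)\le\Per(A)+C|A\triangle\Omega_j|$ whenever $A\triangle\Omega_j$ lies in a ball of radius $1$. If sets with this property converge in $L^1$ to a ball, then their boundaries are eventually radial graphs which converge in $C^{1,\alpha}$, see \cite[Theorem 4.2]{AFM} and \cite[Chapter 26]{Ma}.

In view of \eqref{balls}, $\partial\Omega_j$ is therefore a graph as in (iii). The function $\psi=\psi_j$ is small in $C^{1,\alpha}$ and satisfies $\|\psi\|_{L^1}\le C\vartheta$. The Euler--Lagrange equation is
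\begin{equation}\label{EL}
\mathsf H+v_{\Omega_j}+\varphi_j=\text{const}\qquad\text{on }\partial\Omega_j ,
\end{equation}
where $\mathsf H$ is the mean curvature. By elliptic regularity, $\psi\in C^{2,\alpha}$.

\medskip
\textit{Step 2: The Quantitative Bound.} Translating $\Omega_j$ shows that $\int_{\Omega_j}\nabla\varphi_j=0$. So $|\nabla\varphi_j|\le C\vartheta$ near $\Omega_j$ by \eqref{hess}.

The difference $v_{\Omega_j}-v_{\Omega_j^\circ}$ is a superposition of single layer potentials with bounded densities, on spheres whose radii fill an interval of length $C\|\psi\|_\infty$. Its $C^\alpha$ norm is thus at most $C\|\psi\|_\infty$. The function $v_{\Omega_j^\circ}$ is radial and $C^{1,1}$. Consequently, \eqref{EL} can be written on $\mathbb S^2$ as
\[
a^{kl}\nabla_k\nabla_l\psi=\text{const}+g,\qquad\|g\|_{C^\alpha}\le C\big(\|\psi\|_{C^{1,\alpha}}+\vartheta\big),
\]
with coefficients $a^{kl}$ that are $C^\alpha$-close to the metric. Evaluating at a maximum and at a minimum of $\psi$, we see that the constant is bounded in absolute value by $\|g\|_\infty$. Schauder's estimate gives $\|\psi\|_{C^{2,\alpha}}\le C(\|\psi\|_{C^{1,\alpha}}+\vartheta)$. By interpolation,
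\[
\|\psi\|_{C^{2,\alpha}}\le C\big(\|\psi\|_{L^1}+\vartheta\big)\le C\vartheta .
\]

\medskip
\textit{Step 3: No Nucleus is a Ball.} If $\Omega_j$ were a ball, then $\varphi_j$ would be constant on $\partial\Omega_j$ by \eqref{EL}. Since $\Delta\varphi_j=4\pi\vartheta$, we would have
\[
\varphi_j(x)=\varphi_j(x_j)+\frac{2\pi}3\vartheta|x-x_j|^2
\]
in $\Omega_j$. By analyticity, this identity would extend to the connected set $Q_L\setminus\bigcup_{i\ne j}\overline{\Omega_i}$. Choose $x\in Q_L$ with $|x-x_j|\ge L/4$ and at distance at least $c/\eps$ from all $x_i$. Then \eqref{vbound} and \eqref{harnack} give $\vartheta L^2\le C\eps$, which is false when $\vartheta^{1/3}L$ is large. \qed
\end{appendices}

\end{document}
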